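\documentclass{amsart}
\usepackage{amssymb}
\addtocounter{section}{-1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lu}{\mathfrak{u}}
\newcommand{\Lv}{\mathfrak{v}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title[The Auslander conjecture and density of orbits]
{Proper affine actions, density of orbits, and the Auslander
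conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Auslander conjecture, in every dimension, for
crystallographic groups such that the Zariski closure of the linear
part is the direct product of a reductive group and a unipotent group.
More generally, it is enough that its unipotent radical be centralized
by a maximal split torus, and $\RR^n$ may be replaced by any simply
connected nilpotent Lie group. No invariant volume is assumed. The
proof shows that, once the solvable part of the group has been
removed, the orbit of a compact set fills only a polynomially small
part of a large ball.
\end{abstract}

\maketitle

\section{Notation and conventions}\label{S:notation}

The letter $G$ stands for the identity component of the group of real
points of a linear algebraic $\RR$-group. We fix a Levi decomposition
$G=L\ltimes U$, with $L$ reductive and $U$ the unipotent radical, and
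write $\ell:G\to L$ for the projection. Let $U_0\subset U$ be a
connected Lie subgroup normalized by $L$. We put
$$H=L\ltimes U_0,\qquad X=G/H=U/U_0,\qquad o=eH\in X,$$
and let $\vol$ be a $U$-invariant measure on $X$. Fix a compact
symmetric neighborhood $\cU$ of the identity in $U$. For an integer
$R\ge1$, let $\cU^R$ be the $R$-fold product set, and let
$B_R=\cU^Ro\subset X$. A \emph{proper} action of an abstract group is a
properly discontinuous one.

Let $A=\exp\La$ be the identity component of a maximal $\RR$-split
torus of $L$, and let $\La^+\subset\La$ be a closed Weyl chamber. Let
$L=K\exp(\La^+)K$ be a Cartan decomposition. For $g\in G$, the Cartan
projection of $\ell(g)$ is written $\mu(g)\in\La^+$. It changes by a
bounded amount when $g$ is multiplied on either side by elements of a
compact set. Let $M=Z_K(A)$, let $N^+,N^-\subset L$ correspond to the
positive and the negative roots, and put $P=MAN^+$. The set $N^-MAN^+$
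is Zariski open in $L$, and its elements factor uniquely.

We give $\Lg$ a $K$-invariant inner product for which $\La$ acts by
symmetric operators. We give $\La$ a norm for which all weights of
$\La$ in $\Lg$ have norm at most $1$. From now on, a \emph{weight} is a
weight of $\La$ in $\Lu$. The letters $C$ and $c$ denote positive
constants that may change from line to line, and $d$ denotes a large
integer depending only on $G$.

\section{Introduction}\label{S:introduction}

\subsection{Background}

A subgroup of $\Aff(\RR^n)$ is \emph{crystallographic} if it acts
properly and cocompactly on $\RR^n$. The following problem goes back to
\cite{Au}.

\begin{itemize}
\item \emph{The Auslander conjecture}: Every crystallographic group is
virtually polycyclic.
\end{itemize}

It was proved for $n\le3$ by Fried and Goldman \cite{FG}, for $n\le5$
by Tomanov \cite{To}, and for $n\le6$ by Abels, Margulis and Soifer
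\cite{AMS6}. In arbitrary dimension, it is known when the linear part
preserves a Lorentz form \cite{GK}, lies in a reductive group of real
rank one \cite{GM}, or preserves a form of signature $(n-2,2)$
\cite{AMS05}. It is also known when all simple factors of the Zariski
closure have real rank at most one \cite{To}. The same question has
been asked for affine actions on nilpotent Lie groups \cite{BDD}, and
by Tomanov \cite{To} for the spaces $X=G/H$ of Section
\ref{S:notation}.

Cocompactness cannot be dropped. Nonabelian free groups act properly on
$\RR^3$ \cite{Ma}. For every odd $q$, they act properly on
$\RR^{2q+1}$ with linear part Zariski dense in $\SO(q+1,q)$
\cite{AMS02}.

\subsection{The general theorem}

We place no restriction on the dimension, the real rank, or the
representations that occur. Our only assumption is
\begin{equation}\label{E:star}
\text{$A$ centralizes $U_0$.}\tag{$*$}
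\end{equation}
This does not depend on the choice of $A$. The main result says that
orbits of compact sets are sparse.

\begin{theorem}\label{T:main}
Assume \eqref{E:star}. Let $\Gamma\subset G$ be a Zariski dense
subgroup which is not virtually solvable and acts properly on $X$.
Suppose that $\ell|_\Gamma$ is injective and has discrete image. Then
for every compact set $D\subset X$ there is an integer $C\ge2$ such
that
$$\vol(\Gamma D\cap B_R)\le CR^{-1/2}\vol(B_{CR}),\qquad R\ge1.$$
In particular, $\Gamma D\ne X$.
\end{theorem}

\subsection{Applications to crystallographic groups}

For cocompact actions, the condition on $\ell|_\Gamma$ can be arranged
by passing to a quotient. This answers Tomanov's question for Zariski
dense groups under \eqref{E:star}.

\begin{theorem}\label{T:homogeneous}
Assume \eqref{E:star}. Every Zariski dense subgroup of $G$ that acts
properly and cocompactly on $X$ is virtually polycyclic.
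\end{theorem}

Let $V$ be a connected and simply connected nilpotent Lie group, and
let $\Aff(V)=V\rtimes\Aut(V)$. The \emph{linear hull} of
$\Gamma\subset\Aff(V)$ is the identity component of the Zariski closure
of its image in $\Aut(V)$.

\begin{theorem}\label{T:nil}
Let $\Gamma\subset\Aff(V)$ act properly and cocompactly on $V$. If the
unipotent radical of the linear hull is centralized by a maximal
$\RR$-split torus of the linear hull, then $\Gamma$ is virtually
polycyclic.
\end{theorem}

\begin{corollary}\label{C:affine}
The Auslander conjecture holds for every crystallographic group whose
linear hull is the direct product of a reductive group and a unipotent
group.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(1)] For example, let $S\subset\mathrm{GL}(E)$ be a nontrivial
connected semisimple group, and let $N\subset\mathrm{GL}(E')$ be
unipotent. No crystallographic group of $E\otimes E'$ has linear hull
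$S\times N$. The unipotent factor may be trivial, so completely
reducible linear parts are included.
\item[(2)] We do not prove the full conjecture. Assumption
\eqref{E:star} provides the foliation of Lemma \ref{L:leaves}, and we
know no substitute for it in general. Theorem \ref{T:nil} shows that in
a counterexample, a split torus must act nontrivially on the unipotent
radical of the linear hull.
\end{itemize}
\end{remark}

\subsection{The main idea in the proof}

Suppose that the translates $\gamma D$ cover much of $B_R$. We use the
elements $\gamma$ involved as letters, and form words with them.
Between consecutive letters we insert words that contract strongly.
Properness then bounds the number of ways in which an element of
$\Gamma$ can be spelled. Hence there are more distinct words than the
growth of $\Gamma$ allows. This is the scheme of McMillan's proof of
Kraft's inequality \cite{Mc}.

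Two points need care. First, the inserted words must cost almost
nothing. We achieve this by measuring growth with a minimal linear form
among those that bound it. Second, the component of a letter in $U_0$
can be arbitrarily large compared with $R$. When this forces a longer
insertion, the translate $\gamma D$ meets $B_R$ in a correspondingly
thinner set, and the gain exceeds the loss.

The products in general position of Section \ref{S:aligned} are a
version of the technique of Abels, Margulis and Soifer \cite{AMS95} and
Benoist \cite{Be}. Bounding growth by linear forms is an idea of Quint
\cite{Qu}, and Proposition \ref{P:rho} is an analogue of Ruelle's
inequality \cite{Ru}. We prove the forms of these statements that we
need.

\subsection{Organization of the paper}

Section \ref{S:auxiliary} describes the geometry of $X$. Section
\ref{S:aligned} constructs semigroups on which the Cartan projection is
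almost additive, and Section \ref{S:admissible} estimates their growth.
Theorem \ref{T:main} is proved in Section \ref{S:proof}, and the
applications in Section \ref{S:applications}.

\section{Auxiliary results}\label{S:auxiliary}

We assume \eqref{E:star} in Sections \ref{S:auxiliary}--\ref{S:proof}.

\subsection{Balls}

Since $U$ is nilpotent, we have $\|\log u\|\le CR^d$ for $u\in\cU^R$,
and $\vol(B_R)\le CR^d$. Every compact subset of $X$ lies in some
$B_r$. If $g$ ranges over a compact subset of $G$, then $g$ multiplies
$\vol$ by a factor bounded above and below. Moreover
$gB_R\subset B_{CR}$, because $\ell(g)\cU\ell(g)^{-1}\subset\cU^C$.

\subsection{Weight decompositions}\label{SS:weights}

Fix $v_0$ in the interior of $\La^+$. Let $\Lu^-,\Lu^0,\Lu^+$ be the
sums of the weight spaces whose weights are negative, zero and positive
on $v_0$. Let $U^-,U^0,U^+$ be the corresponding subgroups, and put
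$U^\ge=U^0U^+$. The product map $U^-\times U^0\times U^+\to U$ is a
polynomial bijection with polynomial inverse. We write $[u]$ for the
$U^-$-component of $u\in U$. The group $N^-MA$ normalizes $U^-$, and
$P$ normalizes $U^\ge$. Put
$$Q=P\ltimes U^\ge,\qquad
\rho(a)=-\operatorname{tr}(\operatorname{ad}a|_{\Lu^-})\quad(a\in\La).$$

Let $\Lu=\Lu_1\supset\cdots\supset\Lu_{s+1}=0$ be the lower central
series, and let $\Lv_j$ be the orthogonal complement of
$\Lu^-\cap\Lu_{j+1}$ in $\Lu^-\cap\Lu_j$. As coordinates of
$u\in U^-$ we use the components $x_j\in\Lv_j$ of $\log u$.

\begin{lemma}\label{L:triangular}
For $v\in U$ and $p\in P$, the map $u\mapsto[vpup^{-1}]$ of $U^-$ has
the form
$$x_j\mapsto T_j(p)x_j+f_j(x_1,\ldots,x_{j-1}),\qquad 1\le j\le s.$$
Here $T_j$ is a representation of $P$ on $\Lv_j$ which extends the
adjoint action of $A$. The $f_j$ are polynomials of degree at most $d$
whose coefficients depend continuously on $(v,p)$.
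\end{lemma}

\begin{proof}
The map is polynomial. Its $j$-th coordinate can be computed modulo
$\Lu_{j+1}$, and there $\Lu_j$ is central. So this coordinate does not
involve $x_k$ for $k>j$, and it is affine in $x_j$. The linear part is
the action of $p$ on
$\Lu_j/(\Lu_{j+1}+\Lu_j\cap\Lu^\ge)\cong\Lv_j$.
\end{proof}

\subsection{Leaves and slices}

Let $\Omega^\pm(r)\subset N^\pm$ be the exponentials of the closed
balls of radius $r$. Choose $r_0>0$ so small that the sets
$\Omega^\pm=\Omega^\pm(r_0)$ satisfy
$\Omega^+\Omega^-\subset N^-MAN^+$. For $n^+\in\Omega^+$ and
$n\in\Omega^-$ we write
\begin{equation}\label{E:swap}
n^+n=\tilde n^-\tilde z\tilde n^+,\qquad
\tilde n^\pm\in N^\pm,\quad\tilde z\in MA.
\end{equation}
The three factors stay in a fixed compact set. Let $C_0$ bound the norm
of the logarithm of the $A$-component of $\tilde z$. Put
$$\Xi=\Omega^-P/P\subset L/P,\qquad
Y=\{nuQ\mid n\in\Omega^-,\ u\in U^-\}\subset G/Q.$$
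Thus $Y$ is the preimage of $\Xi$ under $G/Q\to L/P$. For
$\omega=nuQ\in Y$, we put $\|\omega\|=\|\log u\|$ and call
$\Sigma(\omega)=nuQo\subset X$ the \emph{slice} of $\omega$. If
$\omega$ and $g\omega$ lie in $Y$, then
$\Sigma(g\omega)=g\Sigma(\omega)$.

Let $n^+\in\Omega^+$, $u_1\in U$ and $\omega=nuQ\in Y$. By
\eqref{E:swap} and $U=U^-U^\ge$, we have
\begin{equation}\label{E:cross}
n^+u_1^{-1}\omega=v\tilde n^-Q,
\end{equation}
where $v\in U^-$ depends continuously on $(n^+,u_1,\omega)$.

\begin{lemma}\label{L:leaves}
\begin{itemize}
\item[(1)] The group $U_0$ lies in $U^0$, normalizes $U^-$, and
commutes with $N^\pm$. Hence the sets $uU^-o$ with $u\in U$, called
\emph{leaves}, are the fibers of the projection
$\pi:X\to U/U^-U_0$.
\item[(2)] Every leaf meets every slice in exactly one point.
\item[(3)] The measure $\vol$ is the integral of the Haar measure of
$U^-$ on the leaves against an invariant measure $\nu$ on $U/U^-U_0$.
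If $U^-\ne\{e\}$, then $\nu(\pi(B_R))\le CR^{-1}\vol(B_{2R})$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By \eqref{E:star}, $\Lu_0$ has weight $0$, so it preserves each
weight space. The bracket of a root vector with $\Lu_0$ lies in $\Lu_0$
and has nonzero weight, so it vanishes.

(2) By \eqref{E:cross} with $n^+=e$, we have
$u_1^{-1}\Sigma(\omega)=v\tilde n^-U^\ge o$. The element $v\tilde n^-$
preserves $U^-o$. Also $U^-o\cap U^\ge o=\{o\}$, since
$U_0\subset U^\ge$. Hence $u_1U^-o\cap\Sigma(\omega)$ is one point.

(3) The first assertion holds because $U$, $U^-U_0$ and $U_0$ are
unimodular. If $U^-\ne\{e\}$, then $U^-\cap\cU^R$ has Haar measure at
least $cR$. For $u\in\cU^R$, the subset $u(U^-\cap\cU^R)o$ of the leaf
through $uo$ lies in $B_{2R}$. The inequality follows.
\end{proof}

\section{Aligned semigroups}\label{S:aligned}

In Sections \ref{S:aligned}--\ref{S:proof}, $\Gamma$ is as in Theorem
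\ref{T:main}. A Zariski dense subgroup of $L$ contains an element
conjugate into $M\exp(\operatorname{int}\La^+)$ \cite{BL,Pr}. After
conjugating $A$, we may therefore fix $\gamma_0\in\Gamma$ with
$\ell(\gamma_0)\in M\exp(\operatorname{int}\La^+)$.

Let $n^-,n_1^-\in\Omega^-$, $n^+,n_1^+\in\Omega^+$ and $z,z_1\in MA$.
Applying \eqref{E:swap} to $n^+n_1^-$ gives
\begin{equation}\label{E:product}
(n^-zn^+)(n_1^-z_1n_1^+)=(n^-z\tilde n^-z^{-1})\,(z\tilde zz_1)\,
(z_1^{-1}\tilde n^+z_1n_1^+).
\end{equation}
Choose $t_0\ge C_0$ so large that
$$\Omega^-(r_0/2)\,z\tilde n^-z^{-1}\subset\Omega^-,\qquad
z^{-1}\tilde n^+z\,\Omega^+(r_0/2)\subset\Omega^+$$
whenever $z\in Me^a$ and $\alpha(a)\ge t_0$ for all simple roots
$\alpha$. We call $\gamma\in\Gamma$ \emph{aligned} if
$\ell(\gamma)\in\Omega^-(r_0/2)Me^a\Omega^+(r_0/2)$ for such an $a$.
Let $\cS$ be the semigroup generated by the aligned elements. A set
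$F\subset\cS$ is \emph{separated} if the sets $\ell(b)\Xi$, $b\in F$,
are pairwise disjoint.

\begin{lemma}\label{L:aligned}
\begin{itemize}
\item[(1)] For $w\in\cS$ we have
$\ell(w)\in\Omega^-Me^{a(w)}\Omega^+$ with a unique $a(w)\in\La^+$.
Moreover $wY\subset Y$, $\|a(w)-\mu(w)\|\le C$, and
$$\|a(ww')-a(w)-a(w')\|\le C_0,\qquad w,w'\in\cS.$$
\item[(2)] There is a finite set $\Lambda\subset\Gamma$ such that for
every $\gamma\in\Gamma$, some element of $\Lambda\gamma\Lambda$ is
aligned.
\item[(3)] There is an integer $C_1$ such that every $F\subset\cS$ with
$\operatorname{diam}a(F)\le2$ is a union of $C_1$ separated sets.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We show by induction on the number of aligned factors that
$\ell(w)$ has the stated form, with $\alpha(a(w))\ge t_0$ for all
simple roots $\alpha$. Splitting off the first factor in
\eqref{E:product} controls the $N^-$-component and the $A$-component.
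Splitting off the last factor controls the $N^+$-component. The same
formula gives the inequality for $a(ww')$, and shows that aligned
elements map $\Xi$ into $\Xi$. The comparison with $\mu$ holds because
$\Omega^\pm$ are compact.

(2) Let $E\subset L$ be compact. By Zariski density and compactness,
finitely many elements of $\ell(\Gamma)$ suffice to move each point of
$E$, by left multiplication, into a fixed compact subset of $N^-MAN^+$.
The same holds for right multiplication. Write
$\ell(\gamma)=ke^\mu k'$, and choose $g'$ from a finite set so that
$k'\ell(g')=n^-zn^+$ with bounded factors. Then
$\ell(\gamma g')=he^\mu zn^+$, where $h=ke^\mu n^-e^{-\mu}$ is bounded.
Choose $g$ from a finite set so that $\ell(g)h=n_1^-z_1n_1^+$ with
bounded factors. Since $e^{-\mu}n_1^+e^\mu$ is bounded, we get
$\ell(g\gamma g')=n_2^-z_2e^\mu n_2^+$ with $n_2^\pm$ and $z_2$
bounded. So $\gamma_0^jg\gamma g'\gamma_0^j$ is aligned for a large $j$
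independent of $\gamma$.

(3) Let $b,b_1\in F$, with $\ell(b)=n^-zn^+$ and
$\ell(b_1)=n_1^-z_1n_1^+$. Suppose that $\ell(b)\Xi$ meets
$\ell(b_1)\Xi$. Then
$n^-z\tilde n^-z^{-1}=n_1^-z_1\tilde n_1^-z_1^{-1}$ with
$\tilde n^-,\tilde n_1^-$ as in \eqref{E:swap}. Therefore
$$\ell(b^{-1}b_1)=(n^+)^{-1}\tilde n^-(z^{-1}z_1)
(\tilde n_1^-)^{-1}n_1^+$$
lies in a fixed compact set. As $\ell|_\Gamma$ is injective with
discrete image, $b^{-1}b_1$ lies in a fixed finite set. So the graph on
$F$ formed by such pairs has bounded degree, and it can be colored with
a bounded number of colors.
\end{proof}

Let $\cC\subset\La^+$ be the set of all limits of sequences
$\mu(\gamma_n)/t_n$, with $\gamma_n\in\Gamma$ and $t_n\to\infty$. This
is the limit cone of \cite{Be}. By Lemma \ref{L:aligned}(1) and (2), it
is closed under addition, hence convex. For $w\in\cS$, every limit
point of $a(w^k)/k$ lies in $\cC$ and within $C_0$ of $a(w)$. Hence
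$\mu(\Gamma)$ lies at bounded distance from $\cC$.

Call a weight \emph{null} if it vanishes on $\cC$. Null weights are
bounded on $a(\cS)$. Because of $\gamma_0$, no root vanishes on $\cC$.
So the kernels of the non-null weights cut $\cC$ into finitely many
closed cones $\cK$, each containing a vector $v_0$ on which no root and
no non-null weight vanishes.

Fix such $\cK$ and $v_0$, and use $v_0$ in Section \ref{SS:weights}.
Then the weights of $\Lu^0$ are the null ones. We call $w\in\cS$
\emph{deep} if
\begin{align*}
\chi(a(w))&\ge C_0+1&&\text{for all weights $\chi$ of $\Lu^+$},\\
\chi(a(w))&\le-C_0-1&&\text{for all weights $\chi$ of $\Lu^-$}.
\end{align*}
The deep elements form a semigroup $\cS_\cK$. Since $v_0\in\cC$, there
are $\beta\in\cS$ that satisfy these inequalities with an arbitrarily
large margin.

\begin{lemma}\label{L:deep}
\begin{itemize}
\item[(1)] There is a finite set $\Lambda'\subset\Gamma$ such that for
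every $\gamma\in\Gamma$, the set $\Lambda'\gamma\Lambda'$ meets one of
the semigroups $\cS_\cK$.
\item[(2)] Each $\cS_\cK$ contains a separated set with two elements.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If $w\in\Lambda\gamma\Lambda$ is aligned, then $a(w)$ is at bounded
distance from some $\cK$. So $\beta w\in\cS_\cK$ for a fixed $\beta$,
depending only on $\cK$, with a large margin.

(2) By the Tits alternative \cite{Ti}, $\Gamma$ contains a free group
of rank two. On it, $\|\mu\|$ grows at most linearly with the word
length. So there are unit balls in $\La$ that contain $\mu(\gamma)$ for
arbitrarily many $\gamma$. By Lemma \ref{L:aligned}(2) and (3), $\cS$
contains a separated pair $\{b,b'\}$. If the margin of $\beta$ is large
enough, the separated pair $\{b\beta,b'\beta\}$ lies in $\cS_\cK$.
\end{proof}

Let $-\chi_1,\ldots,-\chi_q$ be the weights of $\Lu^-$. In the next
lemma it is essential that $c_0$ does not depend on $F$.

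\begin{lemma}\label{L:contraction}
There are $c_0,t_1>0$ with the following property. Let $t\ge t_1$, and
let $F\subset\cS$ be a finite set with $\chi_i(a(b))\ge t$ for all
$b\in F$ and all $i$. Then there is a nonempty compact set
$Y_F\subset Y$ such that $F^m\omega\subset Y_F$ whenever $\omega\in Y$
and $\log(2+\|\omega\|)\le c_0mt$.
\end{lemma}

\begin{proof}
Let $b=u_b\ell(b)\in F$ with $u_b\in U$, and let $\omega=nuQ$. By
\eqref{E:product}, $\ell(b)n=n'p$, where $n'\in\Omega^-$ and
$e^{-a(b)}p$ lies in a compact subset of $P$ independent of $F$. Then
$$b\omega=n'[vpup^{-1}]Q,\qquad v=n'^{-1}u_bn'.$$
In Lemma \ref{L:triangular} we thus have $\|T_j(p)\|\le C_2e^{-t}$,
with $C_2$ independent of $F$. The coefficients of the $f_j$ are
bounded in terms of $F$.

Put $e_j=(2d)^j$ and $h(\omega)=\max_j\|x_j\|^{1/e_j}$. If
$h=h(\omega)\ge1$, the coordinates $x_j'$ of $b\omega$ satisfy
$$\|x_j'\|\le C_2e^{-t}h^{e_j}+C_Fh^{e_j/2}.$$
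Choose $t_1>0$ with $2C_2\le e^{t_1/2}$, and put $c_0=1/(2e_s)$. If $h$
is large in terms of $F$, then $\|x_j'\|\le e^{-t/2}h^{e_j}$. Hence,
for some $C_F'\ge1$,
$$h(b\omega)\le\max\{e^{-c_0t}h(\omega),C_F'\},\qquad
b\in F,\ \omega\in Y.$$
Since $h(\omega)\le2+\|\omega\|$, we may take $Y_F=\{h\le C_F'\}$.
\end{proof}

\section{Admissible linear forms}\label{S:admissible}

We keep $\cK$ fixed. For $\varphi\in\La^*$ and a finite set
$F\subset\cS_\cK$, put
$$Z_\varphi(F)=\sum_{b\in F}e^{-\varphi(a(b))}.$$
Product sets such as $F^k$ are subsets of $\Gamma$, so their elements
are counted once. If $F$ is separated, an element $w\in FF'$ determines
its factor $b\in F$, because $\ell(w)\Xi\subset\ell(b)\Xi$. Thus
\begin{equation}\label{E:super}
Z_\varphi(FF')\ge e^{-C_0\|\varphi\|}Z_\varphi(F)Z_\varphi(F')
\qquad\text{if $F$ is separated.}
\end{equation}
If $F$ and $F'$ are both separated, then so is $FF'$.

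\begin{definition}
A form $\varphi\in\La^*$ is \emph{admissible} if
$Z_\varphi(F)\le e^{C_0\|\varphi\|}$ for every finite separated set
$F\subset\cS_\cK$.
\end{definition}

The admissible forms make up a closed subset of $\La^*$.

\begin{lemma}\label{L:admissible}
A form $\varphi$ is admissible if and only if, for every finite
$F\subset\cS_\cK$, the sequence $Z_\varphi(F^k)$ is bounded by a
polynomial in $k$. In particular, if $\varphi$ is admissible and
$\varphi'\ge\varphi$ on $a(\cS_\cK)$, then $\varphi'$ is admissible.
\end{lemma}

\begin{proof}
The set $a(F^k)$ is covered by $O(k^{\dim\La})$ unit balls. By Lemma
\ref{L:aligned}(3), $F^k$ is a union of $O(k^{\dim\La})$ separated
sets. This gives one implication. Conversely, if a separated set $F$
has $Z_\varphi(F)>e^{C_0\|\varphi\|}$, then $Z_\varphi(F^k)$ grows
exponentially by \eqref{E:super}.
\end{proof}

\begin{proposition}\label{P:rho}
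The form $\rho$ is admissible, and $U^-\ne\{e\}$.
\end{proposition}

\begin{proof}
Fix a finite set $F\subset\cS_\cK$. In this proof all bounds may depend
on $F$, but not on $k$. Let $w=b_1\cdots b_k$ with $b_i\in F$. Put
$a_0=0$, $a_i=a(b_1\cdots b_i)$ and $\delta_i=a_i-a_{i-1}$. The
$\delta_i$ are bounded. On them, the weights of $\Lu^+$ are at least
$1$ and the weights of $\Lu^-$ are at most $-1$.

Let $n^-$ be the $N^-$-component of $\ell(w)$. By \eqref{E:product},
$\ell(b_1\cdots b_i)=n^-e^{a_i}l_i$ with $l_i\in L$ bounded, for
$0\le i\le k$. So $b_i=l_{i-1}^{-1}v_ie^{\delta_i}l_i$ with $v_i\in U$
bounded. Thus $w=l_0^{-1}yl_k$, where
$$y=v_1e^{\delta_1}\cdots v_ke^{\delta_k}=u^-e^{a_k}u^0u^+$$
for unique $u^\pm\in U^\pm$ and $u^0\in U^0$. We claim that $u^\pm$ are
bounded and $u^0\in\cU^{Ck}$.

Put $u_{k+1}=e$, and define $u_i\in U^-$ and $q_i\in U^\ge$ by
$v_ie^{\delta_i}u_{i+1}e^{-\delta_i}=u_iq_i$. Lemma
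\ref{L:triangular} applies to this recursion, with
$\|T_j\|\le e^{-1}$. By induction on $j$, the $j$-th coordinates of all
the $u_i$ are bounded. So the $u_i$ and the $q_i$ are bounded. We have
$y=u_1q_1e^{\delta_1}\cdots q_ke^{\delta_k}$, which gives
$$u^-=u_1,\qquad
u^0u^+=\prod_{i=1}^ke^{-(a_k-a_{i-1})}q_ie^{a_k-a_{i-1}}.$$
The factors of this product are bounded, because the weights of
$\Lu^\ge$ are bounded below on the vectors $a_k-a_{i-1}$. Hence
$u^0u^+\in\cU^{Ck}$. The argument used for $u^-$, applied to $y^{-1}$
with $U^-$ and $U^+$ exchanged, shows that $u^+$ is bounded. This
proves the claim.

Choose a compact set $D\subset X$ containing all the sets
$(u^+l_k)^{-1}B_1$. Then
$$wD\supset l_0^{-1}u^-\,(e^{a_k}u^0e^{-a_k})\,(e^{a_k}B_1\cap B_1).$$
The right side lies in $B_{Ck}$, since the null weights are bounded on
$a_k$. Near $o$, the action of $A$ is linear in exponential coordinates
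on an $A$-invariant complement of $\Lu_0$. So the right side has volume
at least $ce^{-\rho(a(w))}$. By properness, the translates $\gamma D$
cover each point a bounded number of times. Therefore
$Z_\rho(F^k)\le C\vol(B_{Ck})\le Ck^d$, and $\rho$ is admissible.

By Lemma \ref{L:deep}(2), the zero form is not admissible. So
$\rho\ne0$, and $U^-\ne\{e\}$.
\end{proof}

We now lower $\rho$ until contraction becomes cheap.

\begin{proposition}\label{P:cheap}
There is an admissible form $\varphi$, with $\varphi\le\rho$ on
$a(\cS_\cK)$, which has the following property. For every
$\varepsilon>0$ and every sufficiently large $t$, there is a finite
separated set $F\subset\cS_\cK$ such that
$$Z_\varphi(F)\ge e^{-\varepsilon t},\qquad
\chi_i(a(b))\ge t\quad(b\in F,\ 1\le i\le q).$$
\end{proposition}

\begin{proof}
Put $\varphi_0=\rho$. Given $\varphi_{i-1}$, let $s_i\ge0$ be the
largest number for which $\varphi_i=\varphi_{i-1}-s_i\chi_i$ is
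admissible. It exists because the set of such numbers is closed and
contains $0$, and it is bounded: test the definition on a one-element
set $\{b\}$, using $\chi_i(a(b))\ge C_0+1$ and $\|\chi_i\|\le1$. Put
$\varphi=\varphi_q$. By Lemma \ref{L:admissible}, $\varphi-\eta\chi_i$
is not admissible for any $i$ and any $\eta>0$.

Let $\eta=\varepsilon/(4q)$, and fix $i$. There is a separated set
whose powers have exponentially growing $Z_{\varphi-\eta\chi_i}$. By
the pigeonhole principle, for every $n$ there is a separated set
$F_i\subset\cS_\cK$ with $\operatorname{diam}a(F_i)\le2$ and
$Z_{\varphi-\eta\chi_i}(F_i)\ge n$. Let $r_i$ be the maximum of
$\chi_i$ on $a(F_i)$. Then
$$ne^{-\eta r_i}\le Z_\varphi(F_i)\le e^{C_0\|\varphi\|}.$$
Taking $n$ large, we may thus assume that $n\ge e^{C_0\|\varphi\|}$ and
$r_i\ge2(C_0+2)$. It follows that $\chi_i\ge mr_i/2$ on $a(F_i^m)$, and
that $Z_\varphi(F_i^m)\ge e^{-\eta mr_i}$ by \eqref{E:super}.

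For $t\ge\max_ir_i$, put $m_i=\lceil2t/r_i\rceil$ and
$F=F_1^{m_1}\cdots F_q^{m_q}$. This set is separated. Multiplication by
a deep element, on either side, does not decrease $\chi_i\circ a$. So
$\chi_i\ge t$ on $a(F)$ for all $i$. Finally,
$Z_\varphi(F)\ge e^{-3q\eta t-qC_0\|\varphi\|}\ge e^{-\varepsilon t}$
when $t$ is large.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

We first treat a single semigroup $\cS_\cK$.

\begin{proposition}\label{P:main}
For every compact set $D\subset X$ there is $C$ such that
$$\sum_{\gamma\in\cS_\cK}\vol(\gamma D\cap B_R)\le
CR^{-1/2}\vol(B_{2R}),\qquad R\ge1.$$
\end{proposition}

\begin{proof}
We may assume that $D=B_r$. With $c_0,t_1$ as in Lemma
\ref{L:contraction}, put
$$\lambda=\frac{d+1}{c_0},\qquad\kappa=\frac1{2(d+1)},\qquad
\varepsilon=\frac\kappa{4\lambda}.$$
Let $\varphi$ be as in Proposition \ref{P:cheap}. Fix a large
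$t\ge t_1$ with $\varepsilon t\ge C_0\|\varphi\|$, a corresponding set
$F$, and the compact set $Y_F$. By \eqref{E:super},
\begin{equation}\label{E:cost}
Z_\varphi(F^m)\ge e^{-2\varepsilon tm},\qquad m\ge1.
\end{equation}
The constants below may depend on $D$ and $F$. The set
$T=\{\gamma\in\cS_\cK\mid\gamma D\cap B_R\ne\emptyset\}$ is finite by
properness, so we may assume that $R$ is large. Put
$$W(\gamma)=\nu(\pi(\gamma D\cap B_R)),\qquad W_R=\nu(\pi(B_R)).$$

\emph{Step 1: packing in a slice.} We claim that for every
$\omega'\in Y$,
\begin{equation}\label{E:packing}
\sum_{\gamma\in T,\ \gamma^{-1}\omega'\in Y_F}W(\gamma)\le C_3W_R,
\end{equation}
where $C_3$ does not depend on $R$ or $\omega'$.

Let $\gamma\in T$, with $\ell(\gamma)=n^-zn^+$, and let
$y\in\gamma D\cap B_R$. Write $y=\gamma u_1o=u_2o$ with $u_1\in\cU^r$
and $u_2\in\cU^R$. Then $u_2^{-1}\gamma u_1\in H$, so
\begin{equation}\label{E:gamma}
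\gamma=u_2\,n^-zu_0n^+\,u_1^{-1}\qquad\text{for some }u_0\in U_0.
\end{equation}
Let $\theta$ be conjugation by $zu_0$. It preserves $U^-$, and its
Jacobian there is $e^{-\rho(a(\gamma))}$. For $v\in U^-$ we have
\begin{equation}\label{E:leaf}
\gamma\bigl(u_1(n^+)^{-1}vo\bigr)=u_2\,n^-\theta(v)(n^-)^{-1}o.
\end{equation}
As $v$ ranges over $U^-$, the right side ranges over the leaf through
$y$.

Now let $\omega\in Y_F$, and take $v$ as in \eqref{E:cross}. The point
$u_1(n^+)^{-1}vo$ lies in $\Sigma(\omega)$. It also lies in a compact
set $D'$ that depends only on $D$ and $Y_F$. So the leaf through $y$
meets $\Sigma(\gamma\omega)$ at a point of $\gamma D'$.

By Lemma \ref{L:leaves}(2), a given leaf meets $\Sigma(\omega')$ in a
single point $x$. We have shown that $x\in\gamma D'$ for every $\gamma$
in \eqref{E:packing} such that $\gamma D\cap B_R$ meets this leaf. By
properness, the number of these $\gamma$ is bounded. Integrating over
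$\pi(B_R)$ gives \eqref{E:packing}.

\emph{Step 2: the size of the component in $U_0$.} For $\gamma\in T$,
let $\tau(\gamma)$ be the minimum of $\max\{1,\|d\theta|_{\Lu^-}\|\}$
over all choices of $y,u_1,u_2$ in \eqref{E:gamma}. We claim that
\begin{gather}
\vol(\gamma D\cap B_R)\le Ce^{-\rho(a(\gamma))}
\min\{1,R^d/\tau(\gamma)\}\,W(\gamma),\label{E:thin}\\
\|\gamma\omega\|\le C(R\tau(\gamma))^d,\qquad\omega\in Y_F.
\label{E:size}
\end{gather}

Suppose that the point \eqref{E:leaf} lies in $\gamma D\cap B_R$. Then
$vo$ lies in a fixed ball $B_{r'}$, and
$n^-\theta(v)(n^-)^{-1}o\in B_{2R}$. If $v'\in U^-$ and $v'o=uo$ with
$u\in U$, then $v'=[u]$. Hence
$$\|\log v\|\le C,\qquad\|d\theta(\log v)\|\le CR^d.$$
These conditions confine $\log v$ to the intersection of a fixed ball
with a slab of width $CR^d/\|d\theta|_{\Lu^-}\|$. So the leaf through
$y$ meets $\gamma D\cap B_R$ in a set of Haar measure at most
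$Ce^{-\rho(a(\gamma))}\min\{1,R^d/\tau(\gamma)\}$. Now \eqref{E:thin}
follows from Lemma \ref{L:leaves}(3).

For \eqref{E:size}, use a choice that attains $\tau(\gamma)$. Recall
that $zu_0\in Q$ and that $u_0$ commutes with $N^-$. By
\eqref{E:cross} and \eqref{E:gamma},
$$\gamma\omega=u_2\,n^-\theta(v)(n^-)^{-1}\,n'Q,\qquad
n'=n^-z\tilde n^-z^{-1}\in\Omega^-,$$
with $v$ bounded. The $U^-$-coordinate of $\gamma\omega$ is therefore a
polynomial in $\log u_2$ and $\log\theta(v)$. Its coefficients are
bounded, and its degree depends only on $G$. This gives \eqref{E:size}.

Put $m(\gamma)=\lceil\lambda t^{-1}\log(R\tau(\gamma))\rceil$ and
$T_m=\{\gamma\in T\mid m(\gamma)=m\}$. Since $R$ is large,
\eqref{E:size} and Lemma \ref{L:contraction} give
\begin{equation}\label{E:return}
F^mT_mY_F\subset Y_F.
\end{equation}

\emph{Step 3: counting words.} Fix $m$ with $T_m\ne\emptyset$, and fix
$\omega_0\in Y_F$. We claim that for $x\in(F^mT_m)^k$,
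\begin{equation}\label{E:spelling}
\sum W(\gamma_1)\cdots W(\gamma_k)\le(C_3W_R)^k,
\end{equation}
where the sum runs over all factorizations
$x=b_1\gamma_1\cdots b_k\gamma_k$ with $b_j\in F^m$ and
$\gamma_j\in T_m$.

Indeed, $x\omega_0\in b_1Y$ and $F^m$ is separated, so $x$ determines
$b_1$. Put $\omega'=b_1^{-1}x\omega_0\in Y$. By \eqref{E:return}, every
possible $\gamma_1$ satisfies $\gamma_1^{-1}\omega'\in Y_F$. So
\eqref{E:spelling} follows from \eqref{E:packing} by induction on $k$.

Multiply \eqref{E:spelling} by $e^{-\varphi(a(x))}$ and sum over $x$.
By Lemma \ref{L:aligned}(1), we obtain
$$\Bigl(e^{-2C_0\|\varphi\|}Z_\varphi(F^m)
\sum_{\gamma\in T_m}e^{-\varphi(a(\gamma))}W(\gamma)\Bigr)^k
\le(C_3W_R)^k\,Z_\varphi\bigl((F^mT_m)^k\bigr).$$
The last factor grows at most polynomially in $k$, by Lemma
\ref{L:admissible}. Take $k$-th roots and let $k\to\infty$. Using
\eqref{E:cost} and $\varphi\le\rho$, we get
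\begin{equation}\label{E:kraft}
\sum_{\gamma\in T_m}e^{-\rho(a(\gamma))}W(\gamma)\le
Ce^{2\varepsilon tm}W_R,
\end{equation}
with $C$ independent of $m$ and $R$.

\emph{Step 4: summation.} For $\gamma\in T_m$ we have
$\log(R\tau(\gamma))\ge(m-1)t/\lambda$. Hence
$$\min\{1,R^d/\tau(\gamma)\}\le(R^d/\tau(\gamma))^\kappa
=R^{1/2}(R\tau(\gamma))^{-\kappa}\le CR^{1/2}e^{-4\varepsilon tm}.$$
Together with \eqref{E:thin} and \eqref{E:kraft}, this yields
$$\sum_{\gamma\in T}\vol(\gamma D\cap B_R)\le
CR^{1/2}W_R\sum_{m\ge1}e^{-2\varepsilon tm}\le CR^{1/2}W_R.$$
Finally, $W_R\le CR^{-1}\vol(B_{2R})$ by Proposition \ref{P:rho} and
Lemma \ref{L:leaves}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\Lambda'$ be as in Lemma \ref{L:deep}(1), and put
$D_1=\Lambda'^{-1}D$. For $\gamma\in\Gamma$, choose $g,g'\in\Lambda'$
such that $\hat\gamma=g\gamma g'$ lies in some $\cS_\cK$. Then
$$g(\gamma D\cap B_R)\subset\hat\gamma D_1\cap B_{CR}.$$
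The map $\gamma\mapsto\hat\gamma$ has fibers of bounded size, and there
are finitely many cones $\cK$. So the inequality in the theorem follows
from Proposition \ref{P:main}, applied to $D_1$.

If $\Gamma D=X$, then $\vol(B_{CR})\ge C^{-1}R^{1/2}\vol(B_R)$ for all
$R$. So $\log\vol(B_{C^j})$ grows at least quadratically in $j$. This
contradicts the polynomial growth of $\vol(B_R)$.
\end{proof}

\section{Proofs of Theorems \ref{T:homogeneous} and \ref{T:nil}}
\label{S:applications}

The reductions in this section are of a standard kind; compare
\cite{GH,To}. We use three classical facts, for which see \cite{Ra}.

\begin{itemize}
\item A discrete subgroup of a real unipotent group is cocompact in its
Zariski closure.
\item (Auslander, \cite[Thm.~8.24]{Ra}) Let $\Gamma$ be a discrete
subgroup of a Lie group $G$, and let $G_1$ be a closed connected
solvable normal subgroup. Then the closure of the image of $\Gamma$ in
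$G/G_1$ has solvable identity component.
\item A discrete solvable subgroup of $\mathrm{GL}(n,\RR)$ is
polycyclic.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{T:homogeneous}]
A subgroup acting properly is discrete, so it suffices to prove virtual
solvability. Let $(G,H,\Gamma)$ be a counterexample with $\dim X$
minimal. The group $\Gamma$ is finitely generated and linear, so we may
assume that it is torsion-free. It then meets the kernel of the
$G$-action trivially. Dividing by this kernel preserves \eqref{E:star},
so we may assume that $G$ acts faithfully. We show that Theorem
\ref{T:main} applies, which contradicts cocompactness.

Let $\Delta=\Gamma\cap U$, and let $N$ be its Zariski closure. Then $N$
is normal in $G$, and $N=\Delta E$ with $E$ compact. If $D\subset X$ is
compact and $\gamma D$ meets $ND$, then $\delta\gamma D$ meets $ED$ for
some $\delta\in\Delta$. Hence the Zariski dense subgroup
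$\Gamma/\Delta$ of $G/N$ acts properly on $N\backslash X=U/NU_0$. This
action is cocompact and satisfies \eqref{E:star}, and $\Gamma/\Delta$
is not virtually solvable. If $N$ were nontrivial, faithfulness would
give $\dim N\backslash X<\dim X$. So $\Gamma\cap U=\{e\}$.

Let $\gamma=zu\in\Gamma$, with $z$ in the center $Z(L)$ and $u\in U$.
Its commutators with $\Gamma$ lie in $\Gamma\cap U$, so $\gamma$ is
central in $G$. In particular $z$ commutes with $u$. Thus $z$ and $u$
are the Jordan components of $\gamma$, and they are central as well. A
central element of $H$ acts trivially on $X$, so $z=e$, and then
$\gamma=e$. Hence $\Gamma$ maps injectively to the semisimple group
$S=L/Z(L)$.

By Auslander's theorem, the closure of the image of $\Gamma$ in $S$ has
a solvable Lie algebra. By Zariski density this is an ideal, so it is
zero. Thus the image of $\Gamma$ in $S$ is discrete. It follows that
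$\ell|_\Gamma$ is injective with discrete image, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:nil}]
Let $G=L\ltimes U$ be the identity component of the Zariski closure of
$\Gamma$ in $\Aff(V)$. Passing to a subgroup of finite index, we assume
that $\Gamma\subset G$ and that $\Gamma$ is torsion-free. A maximal
reductive subgroup of $\Aut(V)$ is maximal reductive in $\Aff(V)$, and
every reductive subgroup is conjugate into it \cite{Mo}. So $L$ fixes a
point $o\in V$.

The orbit $Go=Uo$ is a closed contractible submanifold of $V$, being an
orbit of a unipotent group. The group $\Gamma$ acts freely, properly
and cocompactly on both $Go$ and $V$. So both dimensions equal the
cohomological dimension of $\Gamma$, and $Go=V$. The stabilizer of $o$
is $H=L\ltimes U_0$, where $U_0=U\cap H$ is connected.

The projection to $\Aut(V)$ is injective on $H$. It maps $U$ into the
unipotent radical of the linear hull, and $A$ into a split torus of the
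linear hull. Maximal split tori are conjugate, so the two images
commute by hypothesis. Hence \eqref{E:star} holds, and Theorem
\ref{T:homogeneous} applies.
\end{proof}

Corollary \ref{C:affine} follows by taking $V=\RR^n$, since every torus
of such a direct product lies in the reductive factor.

\end{document}
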